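\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sn}{\mathfrak{S}_n}
\newcommand{\cost}{\operatorname{cost}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}

\title{Optimal Locality for Sampling Permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A sampler has locality $d$ if each of its output symbols depends on at most
$d$ independent uniform input cells. We show that the locality needed to
sample a uniform permutation of $[n]$ from cells over $[n]$ is
$\Theta(n/\log n)$, for every fixed error in $(0,1)$. The previous lower
bound was $n^{\varepsilon}$ for a small constant $\varepsilon$. More
generally, if the outputs read on average at most $b\le cn$ random bits, then
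the error is at least $1-\exp(-cn/b)$. Consequently, a representation of
permutations which is evaluated by $b\le cn$ nonadaptive bit probes has
$\Omega(n/b)$ redundant bits, while two redundant bits suffice for
$b=(2+o(1))n$. We also show that sampling with error $1/100$ in
$\rho\le\log n/\log\log n$ rounds of adaptivity takes $n^{\Theta(1/\rho)}$
probes per output.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $[n]=\{1,\ldots,n\}$, $n\ge2$, and let $\Sn\subset[n]^n$ be the set of
permutations. A \emph{sampler} over a finite alphabet $\Sigma$ is a map
$F=(F_1,\ldots,F_n):\Sigma^m\to[n]^n$, where the number $m$ of input
\emph{cells} is unrestricted. Let $U$ be the uniform distribution on the
inputs. The \emph{overlap} of $F$ is
\[
\gamma(F)=\sum_{\pi\in\Sn}\min\Big\{U(F=\pi),\frac1{n!}\Big\}.
\]
The \emph{error} $1-\gamma(F)$ is the total variation distance between the
output and a uniform permutation. The sampler has \emph{locality} $d$ if each
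$F_i$ depends on at most $d$ cells, i.e., if it is computed by $d$
nonadaptive probes. We write $\log$ for the binary logarithm.

Lower bounds for sampling imply lower bounds for succinct data
structures~\cite{Vio12}, and permutations are a basic object in both
areas~\cite{MRRR,Vio20}. For $\Sigma=[n]$, Viola~\cite{Vio20} proved that
locality $\Omega(\log\log n)$ is necessary. Yu and Zhan~\cite{YZ} improved
this to $\Omega(\log n/\log\log n)$. The best bound known so far is due to
Alekseev, G\"o\"os, Myasnikov, Riazanov, and Sokolov.

\begin{theorem}[\cite{AGMRS}]
\label{thm:old}
If a sampler over $[n]$ has locality $n^\varepsilon$ for a constant
$\varepsilon\le10^{-3}$, then its overlap is at most
$\exp(-n^{1-O(\varepsilon)})$.
\end{theorem}

Their proof fixes the cells with many readers and then looks for a collision
among outputs which read disjoint sets of cells. Above locality about
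$\sqrt n$ such outputs need not exist, as the lines of a projective plane
show. A nearly linear locality bound has since been proved for a different,
specially constructed distribution~\cite{BKMO}. For permutations,
$O(\log^2n)$ fully adaptive probes suffice~\cite{Czu}. The adaptive lower
bound $(\log n)^{1/2-\varepsilon}$ of~\cite{AGMRS} appears to be the best one
known even when only two rounds of probes are allowed.

We determine the order of the optimal locality. Our main result is stated for
bits, so that it applies to every word size.

\begin{theorem}
\label{thm:main}
There is an absolute constant $c>0$ with the following property. If the
outputs of a sampler $F$ over $\{\pm1\}$ depend, on average, on at most $b$
bits, where $1\le b\le cn$, then
\[
\gamma(F)\le\exp(-cn/b).
\]
\end{theorem}

For cells over $[n]$ the bound becomes $\exp(-\Omega(n/(d\log n)))$. We also
construct a sampler with locality $(2+o(1))n/\log n$ and error at most $1/n$.
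Hence the optimal locality is $\Theta(n/\log n)$ for every fixed error in
$(0,1)$.

Section~\ref{sec:tools} collects facts about relative entropy and introduces
envelopes, which are our main tool. Theorem~\ref{thm:main} and its
consequences for cells and data structures are proved in
Section~\ref{sec:main}. Section~\ref{sec:rounds} gives a separate argument for
samplers with a bounded number of rounds. The matching constructions are in
Section~\ref{sec:upper}, and Section~\ref{sec:conclusion} lists what remains
open.

\section{Relative Entropy and Envelopes}
\label{sec:tools}

In this section we define a lower substitute for conditional probability,
which loses little when the underlying bits are biased.

Entropy $H$ and relative entropy $D(\cdot\|\cdot)$ are measured in nats. By
Pinsker's inequality, the total variation distance between $P$ and $Q$ is at
most $\sqrt{D(P\|Q)/2}$. Let $\ln^+z=\max\{\ln z,0\}$. Since
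$z\ln(1/z)\le1/e$, we have
\begin{equation}
\label{eq:logplus}
\E_P\ln^+\frac QP\le\frac1e,\qquad \E_P\ln^+\frac PQ\le D(P\|Q)+\frac1e .
\end{equation}

Carlen, Lieb, and Loss~\cite{CLL} proved that the permanent of an $n\times n$
matrix is at most $n!/n^{n/2}$ times the product of the Euclidean norms of
its rows. We use the known entropy form of this result.

\begin{lemma}
\label{lem:CLL}
Every random element $\pi$ of $\Sn$ satisfies
$\sum_i(\ln n-H(\pi(i)))\le2(\ln n!-H(\pi))$.
\end{lemma}
\begin{IEEEproof}
Let $g_i(v)=n\Pr[\pi(i)=v]$ and let $Q$ be uniform on $\Sn$. The permanent
inequality for the matrix $(\sqrt{g_i(v)})$ says that
$\E_{\sigma\sim Q}\prod_i\sqrt{g_i(\sigma(i))}\le1$. Now apply
$\E_Pf\le D(P\|Q)+\ln\E_Qe^f$ to the law $P$ of $\pi$ and to
$f(\sigma)=\frac12\sum_i\ln g_i(\sigma(i))$.
\end{IEEEproof}

For the rest of the section fix integers $0\le h\le m$ and numbers
$\frac12\ge\lambda_{h+1}\ge\cdots\ge\lambda_m>0$, and put $\lambda_{m+1}=0$.
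A \emph{process} is a sequence $f(t)$, $h\le t\le m$, of functions of
$x\in\{\pm1\}^m$, where $f(t)$ depends only on
$x_{\le t}=(x_1,\ldots,x_t)$.

Let $\nu$ be a distribution on the words with a given prefix
$y\in\{\pm1\}^h$. Its \emph{likelihood} is the process
\[
L_\nu(t)=2^{t-h}\nu(x_{\le t})=\prod_{h<\tau\le t}\ell_\nu(\tau),
\qquad \ell_\nu(\tau)=1+\alpha_\tau(x_{<\tau})\,x_\tau ,
\]
where $\alpha_\tau$ is the conditional mean of $x_\tau$, taken to be zero
after a prefix of probability zero. We call the factors $\ell_\nu(\tau)$ the
\emph{steps} of $\nu$. Conversely, any steps with $|\alpha_\tau|\le1$ define
a distribution. Let $\kappa_\nu(t)\ge0$ be the average of
$\ell_\nu(t)\ln\ell_\nu(t)$ over a uniform $x_t$. It is a function of
$x_{<t}$. Let
\[
\Delta_\nu(t)=\E_\nu\ln L_\nu(t)=\sum_{h<\tau\le t}\E_\nu\kappa_\nu(\tau).
\]
The \emph{cost} of $\nu$ is
\begin{equation}
\label{eq:cost}
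\cost(\nu)=\sum_{t>h}\lambda_t\,\E_\nu\kappa_\nu(t)
=\sum_{t>h}(\lambda_t-\lambda_{t+1})\Delta_\nu(t).
\end{equation}

For $f:\{\pm1\}\to[0,\infty)$ let
$\|f\|_s=\big(\frac12f(1)^s+\frac12f(-1)^s\big)^{1/s}$. Let $C$ be a process
with values in $[0,\infty]$ and with $C(m)$ finite. The \emph{envelope} with
\emph{ceiling} $C$ is the process $V$ given by
\[
V(m)=C(m),\qquad V(t-1)=\min\big\{C(t-1),\ \|V(t)\|_{1-\lambda_t}\big\},
\]
where the mean is taken over $x_t$ only.

\begin{example}
Let $h=0$, $C(t)=\infty$ for $t<m$, and let $C(m)$ be the indicator of the
event that $x_t=1$ for all $t\in S$. Then
$V(0)=\prod_{t\in S}2^{-1/(1-\lambda_t)}$. This is within a constant factor
of the probability $2^{-|S|}$ when $\sum_{t\in S}\lambda_t=O(1)$.
\end{example}

The last assertion of the next lemma is a two-point form of the reverse
H\"older inequality.

\begin{lemma}
\label{lem:twopoint}
Let $f:\{\pm1\}\to[0,\infty)$ and $0<\lambda\le\frac12$. Then
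$\|f\|_{1-\lambda}\le\|f\|_1$ and $\max f\le4\|f\|_{1-\lambda}$. If $Z$ is a
random sign with mean $\theta$, then
$\E f(Z)\ge(1-2\theta^2/\lambda)\|f\|_{1-\lambda}$.
\end{lemma}
\begin{IEEEproof}
By scaling we may assume that $f(z)=1+\alpha z$, $|\alpha|\le1$. Put
$s=1-\lambda$. The first two assertions follow from
$\frac12\le\frac12(1+\sqrt{1-\alpha^2})=\|f\|_{1/2}\le\|f\|_s\le\|f\|_1=1$.
The coefficients $\binom s{2j}$, $j\ge1$, are negative, and so
$\|f\|_s\le\|f\|_s^s\le1-s(1-s)\alpha^2/2\le1-\lambda\alpha^2/4$. Therefore
\[
\E f(Z)=1+\alpha\theta\ge1-\frac{\lambda\alpha^2}4-\frac{\theta^2}\lambda
\ge\|f\|_s-\frac{\theta^2}\lambda
\ge\Big(1-\frac{2\theta^2}\lambda\Big)\|f\|_s .
\]
\end{IEEEproof}

An envelope is large if some distribution of small cost has a likelihood
which stays below a multiple of the ceiling.

\begin{lemma}
\label{lem:var}
Let $V$ be the envelope with ceiling $C$, and suppose that all $C(t)$ are
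positive on the support of $\nu$. Then, on this support, for $h\le t\le m$,
\[
\ln\frac{L_\nu(t)}{V(t)}\le
\E_\nu\Big[\max_{\tau\ge t}\ln\frac{L_\nu(\tau)}{C(\tau)}
+2\sum_{\tau>t}\lambda_\tau\kappa_\nu(\tau)\ \Big|\ x_{\le t}\Big].
\]
\end{lemma}
\begin{IEEEproof}
Equality holds for $t=m$. We pass from $t$ to $t-1$. If $V(t-1)=C(t-1)$, then
the term $\tau=t-1$ of the maximum suffices. Otherwise $V(t-1)=\|V(t)\|_s$
with $s=1-\lambda_t$, and by Jensen's inequality
\[
\ln V(t-1)\ge\frac1s\ln\E_\nu\Big[\frac{V(t)^s}{\ell_\nu(t)}\ \Big|\ x_{<t}\Big]
\ge\E_\nu[\ln V(t)\mid x_{<t}]-\frac{\kappa_\nu(t)}s .
\]
Also, $\ln L_\nu(t-1)=\E_\nu[\ln L_\nu(t)\mid x_{<t}]-\kappa_\nu(t)$.
Subtract, and use $1/s-1\le2\lambda_t$ and the induction hypothesis.
\end{IEEEproof}

\section{Lower Bound Based on Envelopes}
\label{sec:main}

In this section we prove Theorem~\ref{thm:main}. We reveal the input bits in
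decreasing order of their number of readers, and we attach an envelope to
each possible collision $F_i=F_j=v$. Two outputs may share many bits, but for
a typical $v$ the shared bits do little to produce the value $v$. This makes
the collision envelopes large at the start. On an input which yields a
permutation they all end at zero, and such a drop forces the distribution of
these inputs to be far from uniform.

\subsection{Order of the Bits and Planted Distributions}

Let $\eta=10^{-6}$, let $1\le b\le\eta n$, and put $k=\eta n/b$. Thus
$1\le k\le\eta n$. We may assume that $\gamma=\gamma(F)>0$. Put
$r=\ln(1/\gamma)$. Our aim is to show that $r=\Omega(k)$, so we assume from
now on that
\begin{equation}
\label{eq:assume}
r\le\eta k .
\end{equation}

Let $S_i$ be the set of bits on which $F_i$ depends, and let
$p_t=|\{i:t\in S_i\}|/n$. Delete the unread bits and order the others so that
$p_1\ge\cdots\ge p_m>0$. We have $\sum_tp_t\le b$. Let $h$ be the number of
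indices $t$ with $p_t>1/(2k)$. Then $h\le2kb=2\eta n$. We use the notation of
Section~\ref{sec:tools} with this $h$ and with
\[
\lambda_t=kp_t,\qquad h<t\le m .
\]

Define a distribution $\mu$ on the inputs $x$ with $F(x)\in\Sn$ by
\[
\mu(x)=\frac{U(x)}\gamma\min\Big\{1,\frac1{n!\,U(F=F(x))}\Big\}.
\]
Let $X\sim\mu$ and $Y=X_{\le h}$. In this section $F$ stands for $F(X)$ when
it is used as a random variable. Since $\mu\le U/\gamma$ and
$\mu(F=\pi)\le1/(\gamma n!)$, we have
\begin{equation}
\label{eq:budget}
\ln n!-H(F)\le r,\qquad \sum_{t=1}^me_t=D(\mu\|U)\le r,
\end{equation}
where $e_t=\ln2-H(X_t\mid X_{<t})\ge0$.

\begin{remark}
Conditioning on the inputs with many readers is a standard step, used for
example in~\cite{AGMRS,BKMO}. The same reweighting $\mu$ is used
in~\cite{Huang} for another model of permutation sampling.
Inequality~\eqref{eq:shearer} below is a Shearer-type estimate, as
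in~\cite{GLSS}.
\end{remark}

Whenever $\mu(Y=y,F_i=v)>0$ we define the \emph{planted distribution}
$\nu^y_{i,v}$ on the words with prefix $y$. The bits in $S_i\setminus[h]$
have their law under $\mu(\cdot\mid Y=y,F_i=v)$, and the other bits after the
prefix are uniform and independent of them. On its support $F_i=v$. Its steps
equal $1$ outside $S_i$, and they depend only on $y$ and on bits of $S_i$.

\begin{lemma}
\label{lem:info}
Choose $i\in[n]$ uniformly and independently of $X$, and let $y=Y$, $v=F_i$,
and $\nu=\nu^y_{i,v}$. Then
\[
\E\cost(\nu)\le4\eta,\qquad \E\,\E_\nu\ln^+\frac{L_\nu(m)}n\le1 .
\]
Replacing $v$ by an independent uniform value changes the law of $(y,i,v)$ by
at most $1/20$ in total variation.
\end{lemma}
\begin{IEEEproof}
Apply Lemma~\ref{lem:CLL} conditionally on $X_{\le t}$. Since
$H(X_{\le t})\le t$, we obtain
\begin{equation}
\label{eq:prefix}
\frac1n\sum_i\big(\ln n-H(F_i\mid X_{\le t})\big)\le\frac{2(r+t)}n .
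\end{equation}
For $t=h$ the left side is the relative entropy between the two laws in the
last assertion, and the right side is at most $5\eta$. That assertion follows
from Pinsker's inequality.

Let $B=B(i,t)=S_i\cap\{h+1,\ldots,t\}$. Conditioning does not increase
entropy, and hence $|B|\ln2-H(X_B\mid Y)\le\sum_{\tau\in B}e_\tau$. Thus
\begin{equation}
\label{eq:shearer}
\frac1n\sum_i\big(|B|\ln2-H(X_B\mid Y)\big)\le\sum_{\tau>h}p_\tau e_\tau
\le\frac r{2k}\le\frac\eta2 .
\end{equation}
For fixed $i$, the mean of $\Delta_\nu(t)$ is
$|B|\ln2-H(X_B\mid Y)+I(X_B;F_i\mid Y)$, and the mutual information is at
most $\ln n-H(F_i\mid X_{\le t})$. Since $r/n\le\eta^2$,
inequalities~\eqref{eq:prefix} and~\eqref{eq:shearer} give
$\E\Delta_\nu(t)\le2t/n+\eta$. By the order of the bits,
\[
\sum_{t>h}(\lambda_t-\lambda_{t+1})\,t
=h\lambda_{h+1}+\sum_{t>h}\lambda_t\le k\sum_{t=1}^mp_t\le\eta n .
\]
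The bound on the cost now follows from~\eqref{eq:cost}.

Finally, let $B=B(i,m)$. On the support of $\nu$,
\[
\frac{L_\nu(m)}n=\frac{\mu(x_B\mid y)}{2^{-|B|}}\cdot
\frac{1/n}{\mu(F_i=v\mid y)} .
\]
By~\eqref{eq:logplus} and~\eqref{eq:shearer}, the mean of $\ln^+$ of the
first factor is at most $\eta/2+1/e$. For the second factor it is at most
$1/e$. The sum is less than $1$.
\end{IEEEproof}

Put $\delta=40\eta$. A triple $(y,i,v)$ is \emph{good} if $\nu=\nu^y_{i,v}$
is defined, $\cost(\nu)\le\delta$, and $\E_\nu\ln^+(L_\nu(m)/n)\le10$. A
quadruple $(y,i,j,v)$ is \emph{good} if $i\ne j$, the triples $(y,i,v)$ and
$(y,j,v)$ are good, and the inequality
\begin{equation}
\label{eq:shared}
\sum_{t\in S_j,\ t>h}\E_\nu\kappa_\nu(t)\le100\,\delta,
\qquad \nu=\nu^y_{i,v},
\end{equation}
holds both as written and with $i$ and $j$ exchanged.

\begin{lemma}
\label{lem:good}
If $i,j,v$ are uniform in $[n]$ and $Y,i,j,v$ are independent, then
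$(Y,i,j,v)$ is good with probability at least $1/2$.
\end{lemma}
\begin{IEEEproof}
By Lemma~\ref{lem:info} and Markov's inequality, $(Y,i,v)$ is good with
probability at least $1-\frac1{10}-\frac1{10}-\frac1{20}=\frac34$. The two
triples are independent and identically distributed given $(Y,v)$, so by
Jensen's inequality both are good with probability at least $9/16$. For a
fixed good triple, the average over $j$ of the left side
of~\eqref{eq:shared} is $\cost(\nu)/k\le\delta$. By Markov's inequality
again, the required probability is at least
$\frac9{16}-\frac2{100}-\frac1n$. This exceeds $1/2$, as $n\ge1/\eta$.
\end{IEEEproof}

\subsection{Initial Value of the Collision Envelopes}

Let $u_{i,v}$ be the envelope whose ceiling is $\infty$ for $t<m$ and is the
indicator of $F_i(x)=v$ for $t=m$. For $i\ne j$, the \emph{collision
envelope} $V_{i,j,v}$ is the envelope with ceiling
$u_{i,v}(t)\,u_{j,v}(t)$. Let $c_0=e^{-453}$.

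\begin{lemma}
\label{lem:start}
If $(y,i,j,v)$ is good, then $V_{i,j,v}(h)\ge c_0/n^2$ at the prefix $y$.
\end{lemma}
\begin{IEEEproof}
Write $\nu_i,\ell_i,L_i,\kappa_i$ for $\nu^y_{i,v}$ and its associated
quantities, and write $u_i=u_{i,v}$. Do the same for $j$. Let
$A=(S_i\cap S_j)\setminus[h]$. Define a distribution $R$ by the steps $1$ for
$t\in A$ and $\ell_i(t)\ell_j(t)$ for $t\notin A$. These are valid steps,
because outside $A$ one of the two factors is identically $1$. Put
$O_i(t)=\prod_{\tau\in A,\,\tau\le t}\ell_i(\tau)$, and define $O_j(t)$
likewise. Then
\begin{equation}
\label{eq:factor}
L_i(t)L_j(t)=L_R(t)\,O_i(t)\,O_j(t).
\end{equation}

Let $P_i$ have the steps of $\nu_i$ on $A$ and the steps of $R$ elsewhere.
All its steps on $S_i$ are those of $\nu_i$, so the bits of $S_i$ have the
same law under $P_i$ as under $\nu_i$. Its likelihood is $L_R(t)O_i(t)$. By
\eqref{eq:shared},
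\[
D(P_i\|R)=\sum_{t\in A}\E_{\nu_i}\kappa_i(t)\le100\,\delta=0.004 .
\]
Hence $P_i$ and $R$ are at total variation distance less than $1/20$.

Let $G_i$ be the event that the following three conditions hold.
\begin{enumerate}
\item $L_i(t)\le e^{220}\,n\,u_i(t)$ for all $t$.
\item $\sum_{t>h}\lambda_t\kappa_i(t)\le1/2$.
\item $O_i(t)\ge1/20$ for all $t$.
\end{enumerate}
Each condition fails with $P_i$-probability at most $1/20$, as we now check.
The first two involve only $y$ and bits of $S_i$, so we may examine them
under $\nu_i$. By Lemma~\ref{lem:var},
\[
\ln\frac{L_i(t)}{n\,u_i(t)}\le\E_{\nu_i}[W\mid x_{\le t}],\qquad
W=\ln^+\frac{L_i(m)}n+2\sum_{\tau>h}\lambda_\tau\kappa_i(\tau).
\]
The conditional expectations form a nonnegative martingale of mean at most
$10+2\delta\le11$, and Doob's maximal inequality gives the claim for the
first condition. For the second one we use Markov's inequality and
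$\cost(\nu_i)\le\delta$. For the third one, consider the minimal prefixes on
which $O_i(t)<1/20$. They define disjoint events, and on each of them $P_i$
is at most $R/20$.

It follows that $R(G_i)\ge4/5$. By symmetry, $G=G_i\cap G_j$ satisfies
$R(G)\ge1/2$. By~\eqref{eq:factor}, on $G$ we have
\begin{equation}
\label{eq:dom}
L_R(t)\le400\,e^{440}n^2\,u_i(t)u_j(t)\qquad\text{for all }t .
\end{equation}

Let $R'$ use the step of $R$ at time $t$ if
$\sum_{h<\tau\le t}\lambda_\tau\kappa_R(\tau)\le1$, and the step $1$
otherwise. The condition depends only on $x_{<t}$, so $R'$ is a distribution,
and $\cost(R')\le1$. Since $\kappa_R\le\kappa_i+\kappa_j$, the likelihoods of
$R$ and $R'$ agree at all times on $G$. In particular $R'(G)\ge1/2$.

Let $\omega=R'(\cdot\mid G)$. Then $\omega\le2R'$, and
by~\eqref{eq:logplus},
\[
\Delta_\omega(t)\le\ln2+2\,\E_{R'}\ln^+L_{R'}(t)\le2\Delta_{R'}(t)+2 .
\]
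Thus $\cost(\omega)\le2+2\lambda_{h+1}\le3$ by~\eqref{eq:cost}. On the
support of $\omega$ we have $L_\omega(t)\le2L_R(t)$, and~\eqref{eq:dom}
holds. Lemma~\ref{lem:var}, applied to $\omega$ at $t=h$, gives
\[
\ln\frac1{V_{i,j,v}(h)}\le\ln(800\,e^{440}n^2)+6\le\ln\frac{n^2}{c_0}.
\]
\end{IEEEproof}

\subsection{Decay of the Collision Envelopes}

For $v\in[n]$ let
\[
N_v(t)=\sum_iu_{i,v}(t),\qquad \Phi_v(t)=\sum_{i\ne j}V_{i,j,v}(t).
\]
By Lemma~\ref{lem:twopoint}, backward induction, and the choice of the
ceilings,
\begin{equation}
\label{eq:basic}
\sum_vu_{i,v}(t)\le1,\qquad N_v(t)\le4N_v(t-1),\qquad \Phi_v(t)\le N_v(t)^2 .
\end{equation}
We evaluate all processes at $X\sim\mu$. Since $F$ is a permutation,
$N_v(m)=1$ and $\Phi_v(m)=0$.

\begin{lemma}
\label{lem:decay}
$\sum_v\E\min\{\Phi_v(h),1\}\le272\,nr/k$.
\end{lemma}
\begin{IEEEproof}
Let $\theta_t=\E[X_t\mid X_{<t}]$. Pinsker's inequality
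and~\eqref{eq:budget} give $\sum_t\E\theta_t^2\le2r$. Define
\[
\xi_v(t)=\frac{2\theta_t^2}{\lambda_t}\sum_{i:\,t\in S_i}u_{i,v}(t-1),
\qquad \Lambda_v=\sum_{t>h}\E\,\xi_v(t).
\]
Bit $t$ has $np_t$ readers and $\lambda_t=kp_t$. Hence~\eqref{eq:basic} gives
$\sum_v\xi_v(t)\le2n\theta_t^2/k$, and therefore
\begin{equation}
\label{eq:loss}
\sum_v\Lambda_v\le4nr/k .
\end{equation}

Suppose that the ceiling of an envelope $V$ depends only on the bits in a set
$S$. Then so does $V$, and $V(t)\ge V(t-1)$ for $t\notin S$. For $t\in S$,
Lemma~\ref{lem:twopoint} gives
$\E[V(t)\mid X_{<t}]\ge(1-2\theta_t^2/\lambda_t)V(t-1)$; this is trivial when
the factor is negative. We apply these facts with $S=S_i$ and with
$S=S_i\cup S_j$. Using $V_{i,j,v}\le u_{i,v}u_{j,v}$, we obtain
\begin{align}
\E[N_v(t)-N_v(t-1)\mid X_{<t}]&\ge-\xi_v(t),\label{eq:driftN}\\
\E[\Phi_v(t)-\Phi_v(t-1)\mid X_{<t}]&\ge-2N_v(t-1)\,\xi_v(t).
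\label{eq:driftPhi}
\end{align}

Fix $v$. Let $\sigma$ be the first $t\ge h$ with $N_v(t)>2$, and let
$\sigma=\infty$ if there is none. The event $\sigma<t$ is determined by
$X_{<t}$. Multiplying~\eqref{eq:driftN} by its indicator and summing over $t$
gives
\[
\E[N_v(m)-N_v(\sigma);\ \sigma<\infty]\ge-\Lambda_v .
\]
As $N_v(m)=1$ and $N_v(\sigma)>2$, we have $\Pr[\sigma<\infty]\le\Lambda_v$.

Next, multiply~\eqref{eq:driftPhi} by the indicator of $\sigma\ge t$. On this
event $N_v(t-1)\le2$. Summing over $t$ gives
\[
\E[\Phi_v(h);\ \sigma>h]\le
\E[\Phi_v(\min\{\sigma,m\});\ \sigma>h]+4\Lambda_v .
\]
The stopped value is $0$ if $\sigma=\infty$. If $h<\sigma<\infty$, then it is
at most $8^2$ by~\eqref{eq:basic}. Adding the event $\sigma=h$, we conclude
that
\[
\E\min\{\Phi_v(h),1\}\le64\Pr[\sigma<\infty]+4\Lambda_v\le68\Lambda_v .
\]
The lemma follows from~\eqref{eq:loss}.
\end{IEEEproof}

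\subsection{Locality and Redundancy}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:main}]
Assume~\eqref{eq:assume}. By Lemma~\ref{lem:start}, $\min\{\Phi_v(h),1\}$ is
at least $c_0$ times the fraction of pairs $(i,j)\in[n]^2$ for which
$(Y,i,j,v)$ is good. Lemmas~\ref{lem:good} and~\ref{lem:decay} give
$c_0n/2\le272\,nr/k$, i.e., $r\ge c_0k/544$. This also holds
when~\eqref{eq:assume} fails, since $\eta>c_0/544$. The theorem follows with
$c=\eta c_0/544$.
\end{IEEEproof}

\begin{corollary}
\label{cor:cells}
Let $c'=c/10$. A sampler over $[n]$ with locality $d$, where
$1\le d\le c'n/\log n$, has overlap at most $\exp(-c'n/(d\log n))$.
\end{corollary}
\begin{IEEEproof}
At most $nd\le n^2$ cells are read. Generate each of them by reducing a
uniform integer of $\lceil4\log n\rceil$ bits modulo $n$. Every input keeps
at least a fraction $(1-n^{-3})^{n^2}\ge1/2$ of its probability, so the
overlap decreases by a factor of at most $2$. Put $z=c'n/(d\log n)\ge1$.
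Theorem~\ref{thm:main} with $b=5d\log n$ bounds the original overlap by
$2e^{-2z}\le e^{-z}$.
\end{IEEEproof}

The passage to data structures is the reduction of Viola~\cite{Vio12}.

\begin{corollary}
\label{cor:ds}
Suppose that every $\pi\in\Sn$ is stored in $\log n!+R$ bits, and that each
value $\pi(i)$ is computed from at most $b$ bits whose locations depend only
on $i$. If $1\le b\le cn$, then $R\ge cn/b$.
\end{corollary}
\begin{IEEEproof}
Run the queries on a uniform memory, replacing any undefined answer by $1$.
Each permutation is produced with probability at least $2^{-R}/n!$. Hence the
overlap is at least $2^{-R}$, and Theorem~\ref{thm:main} applies.
\end{IEEEproof}

\section{Lower Bound for a Bounded Number of Rounds}
\label{sec:rounds}

In this section the cells are over $[n]$ and all probabilities refer to $U$.
A sampler uses $d$ probes in $\rho$ \emph{rounds} if each $F_i$ is computed
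by reading $\rho$ successive sets of new cells, at most $d$ cells in total,
where each set is determined by the contents read before it. A cell may be
read in different rounds by different outputs.

\begin{theorem}
\label{thm:rounds}
For all sufficiently large $n$, a sampler with error at most $1/100$ which
uses $d\ge1$ probes in $\rho$ rounds satisfies
$(10^6d^5)^{\rho+1}\ge n^{0.9}$.
\end{theorem}

By skipping empty rounds we may assume that $\rho\le d$. We will show that,
once a few cells are fixed, a typical value has only $d^{O(\rho)}$ likely
positions.

\subsection{Exposure of Frequently Read Cells}

Let $W_t\ge0$ be a function of the input for each cell $t$, and let
$\zeta>0$. \emph{Exposure at threshold $\zeta$} repeatedly reveals the first
unrevealed cell $t$ for which the conditional mean of $W_t$, given the
revealed contents, exceeds $\zeta$. It stops when there is no such cell. The
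remaining cells are then independent and uniform. Since
$\zeta\Pr[t\text{ is revealed}]\le\E W_t$, the expected number of revealed
cells is at most $\zeta^{-1}\sum_t\E W_t$.

First let $W_t$ be the number of outputs which read $t$, and use the
threshold $100d$. Let $Y$ be the transcript. On average at most $n/100$ cells
are revealed, so
\begin{equation}
\label{eq:HY}
H(Y)\le0.01\,n\ln n .
\end{equation}
Given $Y=y$, call the unrevealed cells \emph{free}. A \emph{history} $g$ of
length $\ell$ consists of an index $i$ and a possible record, consistent with
$y$, of the first $\ell$ rounds of $F_i$. Let $J(g)$ be the set of free cells
read in $g$. The history \emph{occurs} if these cells have the recorded
contents. A \emph{claim} for $v$ is a history of length $\rho$ with output
$v$. Let $K_v$ be the number of claims for $v$ which occur, and let
$m_v=\E[K_v\mid y]$. Note that $\sum_vm_v=n$.

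Separately for each $v$, we continue with a second exposure at threshold
$1/(100d)$. Now $W_t$ is the number of occurring claims $g$ for $v$ with
$t\in J(g)$. Let $B_v$ be the set of free cells which are revealed, and let
$\beta_v(t)=\Pr[t\in B_v\mid y]$. Then
\begin{equation}
\label{eq:beta}
\sum_t\beta_v(t)\le100\,d^2m_v .
\end{equation}
Call $v$ \emph{resolved} if $K_v=1$ and the occurring claim $g$ satisfies
$J(g)\subseteq B_v$. The idea of finding an almost unique certificate by
querying its likely variables comes from the work on certificate
complexity~\cite{BI} and on Rudich's conjecture~\cite{KSS}.

\begin{lemma}
\label{lem:resolved}
The expected number of resolved values is at least $0.95\,n$.
\end{lemma}
\begin{IEEEproof}
Fix $v$ and condition on the transcripts of both exposures. Let
$z=\Pr[K_v=0]$. Let $g$ be a claim for $v$ which is still possible and has an
unrevealed cell. To condition on $g$, draw an input and overwrite the at most
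$d$ unrevealed cells of $g$. With probability at least $1-z-1/100$, the input
before overwriting has an occurring claim for $v$ which reads none of these
cells. That claim differs from $g$ and survives. Hence
$\Pr[K_v=1\mid g]\le z+1/100$.

Summing over $g$, the probability that $K_v=1$ and $v$ is not resolved is at
most $(z+1/100)\E K_v$. Both $z\,\E K_v$ and $\Pr[K_v\ne1]$ are at most
$z+\E(K_v-1)^+=\E|K_v-1|$. After the conditioning is removed, we obtain
\[
\Pr[v\text{ is not resolved}]\le2\,\E|K_v-1|+\E K_v/100 .
\]
The sum $\sum_v|K_v-1|$ is at most $2n$. It vanishes when the output is a
permutation, which has probability at least $0.99$. Summing over $v$ gives
the bound $0.04\,n+0.01\,n$.
\end{IEEEproof}

\subsection{Lists of Likely Positions}

Put $Q=10^6d^5$.

\begin{lemma}
\label{lem:list}
There are sets $\Gamma(y)\subseteq[n]^2$ with $|\Gamma(y)|\le nQ^{\rho+1}$
such that the expected number of indices $i$ with $(i,F_i)\in\Gamma(Y)$ is at
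least $0.94\,n$.
\end{lemma}
\begin{IEEEproof}
Fix $y$ and $v$, and let $T_a=\{t:\beta_v(t)\ge Q^{-a}\}$. These sets
increase with $a$, and $|T_a|\le100\,d^2m_vQ^a$ by~\eqref{eq:beta}. Call a
history $g$ of length $\ell$, $0\le\ell\le\rho$, \emph{critical} for $v$ if
$J(g)\cap T_{\rho-\ell+1}=\emptyset$ and one of the following holds.
\begin{itemize}
\item $\ell=\rho$ and $g$ is a claim for $v$;
\item $\ell<\rho$ and the round after $g$ reads a cell of $T_{\rho-\ell}$.
\end{itemize}
Every claim for $v$ has a critical prefix. Indeed, take its longest prefix
which satisfies the disjointness condition; the prefix of length zero does.
If its length $\ell$ is less than $\rho$, then it avoids $T_{\rho-\ell}$,
while the next prefix meets this set.

The probabilities of the critical histories of length $\ell$ sum to at most
\begin{equation}
\label{eq:critical}
10^4d^3m_vQ^{\rho-\ell}.
\end{equation}
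For $\ell<\rho$ this holds because a free cell has at most $100d$ readers in
expectation. For $\ell=\rho$ the sum is at most $m_v$.

Let $g$ be critical with $J(g)\ne\emptyset$, so that $\ell\ge1$. Until the
second exposure first enters $J(g)$, it reads only cells outside $J(g)$.
Hence the event $B_v\cap J(g)\ne\emptyset$ is independent of the occurrence
of $g$. Its probability is at most $dQ^{-(\rho-\ell+1)}$.
By~\eqref{eq:critical}, the probability that $B_v$ meets $J(g)$ for some
occurring critical history $g$ is at most
$\rho\cdot10^4d^4m_v/Q\le m_v/100$.

Let $\Gamma(y)$ consist of the pairs $(i,v)$ such that output $i$ has a
history $g$ which is critical for $v$ and has $J(g)=\emptyset$. Such a
history has probability one given $y$. By~\eqref{eq:critical} there are at
most $m_vQ^{\rho+1}$ of them for each $v$, which gives the size bound. If $v$
is resolved, $F_i=v$, and $(i,v)\notin\Gamma(y)$, then $B_v$ meets a critical
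prefix of the occurring claim. The expected number of such $v$ is at most
$n/100$, and Lemma~\ref{lem:resolved} completes the proof.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:rounds}]
Let $\Gamma_i=\{v:(i,v)\in\Gamma(Y)\}$. Then
\[
H(F_i\mid Y)\le\ln2+\E\ln(1+|\Gamma_i|)+\Pr[F_i\notin\Gamma_i]\ln n .
\]
By~\eqref{eq:HY}, Lemma~\ref{lem:list}, and concavity,
$H(F)\le0.07\,n\ln n+n\ln(4Q^{\rho+1})$. On the other hand, the output can be
coupled to equal a uniform permutation with probability at least $0.99$.
Fano's inequality gives $H(F)\ge\ln n!-\ln2-0.01\,n\ln n$. Thus
$Q^{\rho+1}=\Omega(n^{0.92})$.
\end{IEEEproof}

\section{Sampling Based on Enumerative Coding}
\label{sec:upper}

In this section we combine known coding techniques to match the lower bounds.

\subsection{Nonadaptive Sampling and Storage}

Consider a binary tree whose leaves are the $n$ positions, in which an
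internal node $w$ with $n_w$ leaves has a left child with
$\lceil n_w/2\rceil$ leaves. Give $w$ an index $0\le a_w<M_w$, where
$M_w=\binom{n_w}{\lceil n_w/2\rceil}\le2^{n_w}$.

\smallskip
\noindent\textit{Algorithm A:} The root holds the set of values $[n]$. Each
internal node $w$ lists the subsets of size $\lceil n_w/2\rceil$ of its set
in lexicographic order. It passes the subset with index $a_w$ to its left
child, and the complement to its right child. The value which reaches leaf
$i$ is $\pi(i)$.
\smallskip

This is the wavelet tree~\cite{GGV} of $\pi^{-1}$, with each node represented
by enumerative coding~\cite{Cover}. It is a bijection between the families
$(a_w)$ and $\Sn$. The value $\pi(i)$ depends only on the indices on the path
to leaf $i$. The path has at most $\lceil\log n\rceil$ internal nodes, and
their sizes $n_w$ sum to at most $2n+\lceil\log n\rceil$.

\begin{example}
Let $n=4$, and let the root and its left and right children have the indices
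$4,1,0$. The root passes $\{2,4\}$ to the left and $\{1,3\}$ to the right,
and $\pi=(4,2,1,3)$.
\end{example}

\begin{theorem}
\label{thm:upper}
There is a sampler over $[n]$ with locality $2n/\log n+O(\log n)$ and error
at most $1/n$. Permutations can be stored in at most $\log n!+2$ bits so that
each $\pi(i)$ is computed by $2n+O(\log^2n)$ nonadaptive bit probes.
\end{theorem}
\begin{IEEEproof}
For the sampler, give node $w$ its own $\lceil n_w/\log n\rceil+2$ cells.
Read them as an integer and reduce it modulo $M_w$. This produces a uniform
$a_w$ up to error $n^{-2}$, and there are $n-1$ internal nodes.

For storage we use the spill-over technique of
P\u{a}tra\c{s}cu~\cite{Pat}. Each node $w$ passes to its parent a
\emph{spill} with $Z_w$ possible values, where $Z_w=1$ at the leaves. An
internal node with children $w',w''$ combines $a_w$ and their spills into a
nonnegative integer less than $E_w=M_wZ_{w'}Z_{w''}$. It stores the
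$b_w=\max\{0,\lfloor\log(E_w/n^2)\rfloor\}$ low bits and spills the rest.
Then $Z_w=\lceil E_w/2^{b_w}\rceil\le2n^2$ and
$2^{b_w}Z_w\le(1+n^{-2})E_w$. Multiplying over the internal nodes gives
\[
Z_{\rm root}\prod_w2^{b_w}\le(1+n^{-2})^nn!\le2\cdot n! .
\]
Together with the spill of the root we therefore store at most $\log n!+2$
bits. A query reads that spill and the bits on its path, and decodes from the
root down. The probe bound follows from $b_w\le n_w+\log(4n^2)$.
\end{IEEEproof}

Corollaries~\ref{cor:cells} and~\ref{cor:ds} and Theorem~\ref{thm:upper} give
the following.

\begin{corollary}
For every fixed $0<\varepsilon<1$, the least locality of a sampler over $[n]$
with error at most $\varepsilon$ is $\Theta(n/\log n)$. For every fixed
$R\ge2$, the least number of nonadaptive bit probes for evaluating a
permutation stored in at most $\log n!+R$ bits is $\Theta(n)$.
\end{corollary}

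\subsection{Sampling in Several Rounds}

The next construction is a multiway version of the hypergeometric splitting of
Granboulan and Pornin~\cite{GP}.

\begin{theorem}
\label{thm:upperrounds}
For $1\le\rho\le\log n$ there is a sampler over $[n]$ with error at most
$1/n$ which uses $O(\rho\,n^{1/\rho}\log n)$ probes in $\rho$ rounds.
\end{theorem}
\begin{IEEEproof}
Let $K=\lceil n^{1/\rho}\rceil$. To map $N\le n$ numbered slots onto an
interval of $N$ values, split the interval into $K$ fixed parts
$I_1,\ldots,I_K$ of size at most $\lceil N/K\rceil$. A uniform bijection
consists of a uniform word of length $N$ in which each letter $a$ occurs
$|I_a|$ times, together with independent uniform bijections from the
occurrences of each $a$, numbered from left to right, onto $I_a$.

Generate the word on a balanced binary tree over the slots. Each internal
node divides its vector of letter counts between its children according to
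the correct conditional distribution. There are at most
$(n+1)^K\le n^{2K}$ outcomes, so $2K+4$ cells reserved for this node suffice
for error $n^{-4}$. In one round a slot reads the cells on its path. It
learns its letter $a$ and the number of occurrences of $a$ to its left. These
determine its slot in the subproblem for $I_a$, which has its own cells.

After $\rho$ rounds every nonempty interval is a single value. There are at
most $\rho n$ internal nodes in all the trees, so the error is at most
$\rho n^{-3}\le1/n$. Each output reads at most
$\rho(2K+4)\lceil\log n\rceil$ cells.
\end{IEEEproof}

\begin{corollary}
For $1\le\rho\le\log n/\log\log n$, the least number of probes of a
$\rho$-round sampler over $[n]$ with error at most $1/100$ is
$n^{\Theta(1/\rho)}$.
\end{corollary}
\begin{IEEEproof}
In this range $n^{1/\rho}\ge\log n$. Theorem~\ref{thm:rounds} gives the lower
bound $n^{0.09/\rho}/16$, and Theorem~\ref{thm:upperrounds} gives the upper
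bound $O(n^{3/\rho})$.
\end{IEEEproof}

\section{Conclusion}
\label{sec:conclusion}

Sampling a uniform permutation without adaptivity takes $\Theta(n/\log n)$
cell probes per output, and with $\rho$ rounds it takes $n^{\Theta(1/\rho)}$.

Several finer questions remain. We did not optimize the constant in
Theorem~\ref{thm:main}, and we do not know whether the constant $2$ in
Theorem~\ref{thm:upper} is best possible. For $\log n\le b=o(n)$, the
redundancy bound $\Omega(n/b)$ is not matched by the plain array, which has
at least linear redundancy. For $\rho\ge2$ our lower bound covers only small
constant error, and it does not decide whether the exponent is exactly
$1/\rho$.

\begin{thebibliography}{99}

\bibitem{Vio12} E. Viola, ``The complexity of distributions,''
\emph{SIAM J. Comput.}, vol.~41, 2012.

\bibitem{MRRR} J. I. Munro, R. Raman, V. Raman, and S. S. Rao, ``Succinct
representations of permutations and functions,'' \emph{Theoret. Comput.
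Sci.}, vol.~438, 2012.

\bibitem{Vio20} E. Viola, ``Sampling lower bounds: Boolean average-case and
permutations,'' \emph{SIAM J. Comput.}, vol.~49, 2020.

\bibitem{YZ} H. Yu and W. Zhan, ``Sampling, flowers and communication,'' in
\emph{Proc. ITCS}, 2024.

\bibitem{AGMRS} Y. Alekseev, M. G\"o\"os, K. Myasnikov, A. Riazanov, and
D. Sokolov, ``Sampling permutations with cell probes is hard,'' in
\emph{Proc. STOC}, 2026; arXiv:2512.02724.

\bibitem{BKMO} F. Byramji, D. M. Kane, J. Morris, and A. Ostuni, ``On the
advantage of adaptivity for sampling with cell probes,'' arXiv:2605.12873,
2026.

\bibitem{Czu} A. Czumaj, ``Random permutations using switching networks,'' in
\emph{Proc. STOC}, 2015.

\bibitem{CLL} E. Carlen, E. H. Lieb, and M. Loss, ``An inequality of Hadamard
type for permanents,'' \emph{Methods Appl. Anal.}, vol.~13, pp.~1--18, 2006.

\bibitem{Huang} H. Huang, ``Shared randomness and parallel rounds in
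permutation sampling,'' arXiv:2611.01028, 2026.

\bibitem{GLSS} D. Gavinsky, S. Lovett, M. Saks, and S. Srinivasan, ``A tail
bound for read-$k$ families of functions,'' \emph{Random Structures
Algorithms}, vol.~47, 2015.

\bibitem{BI} M. Blum and R. Impagliazzo, ``Generic oracles and oracle
classes,'' in \emph{Proc. FOCS}, 1987.

\bibitem{KSS} J. Kahn, M. Saks, and C. Smyth, ``The dual BKR inequality and
Rudich's conjecture,'' \emph{Combin. Probab. Comput.}, vol.~20, 2011.

\bibitem{GGV} R. Grossi, A. Gupta, and J. S. Vitter, ``High-order
entropy-compressed text indexes,'' in \emph{Proc. SODA}, 2003.

\bibitem{Cover} T. M. Cover, ``Enumerative source encoding,'' \emph{IEEE
Trans. Inform. Theory}, vol.~19, pp.~73--77, 1973.

\bibitem{Pat} M. P\u{a}tra\c{s}cu, ``Succincter,'' in \emph{Proc. FOCS},
2008.

\bibitem{GP} L. Granboulan and T. Pornin, ``Perfect block ciphers with small
blocks,'' in \emph{Proc. FSE}, 2007.

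\end{thebibliography}

\end{document}
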